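# Grand Ensembles of deterministic spin chains. Many-body localization for typical smooth perturbations of the interacting Aubry–André model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove many-body localization, at all energies and uniformly in the length, for interacting spin chains in a strong smooth deterministic field of amplitude $g$, after adding a typical smooth perturbation whose terms of range $\ell$ have size $O(g^{-\beta\ell})$. The exponent $\beta$ can be arbitrarily large. The result applies to the cosine field with golden mean frequency and to any finite-range interaction. For almost every phase we construct a complete set of quasi-local integrals of motion, and for every phase we prove a logarithmic light cone. No hypothesis on level statistics is made.

## 1. Introduction. Formulation of the results

For a finite interval $\Lambda\subset\mathbb Z$, consider the Hilbert space with orthonormal basis $|\sigma\rangle$, $\sigma\in\{0,1\}^\Lambda$, and put $\hat n_x|\sigma\rangle=\sigma_x|\sigma\rangle$. Let $W$ be a Hermitian operator acting on $r\ge2$ consecutive sites, with $\|W\|\le1$, and let $W_x$ be its translates. We study perturbations of
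$$
H^0_\Lambda(\omega)=\sum_x W_x+g\sum_x v_0(T^x\omega)\,\hat n_x. \tag{1.1}
$$
Here $T$ is a dynamical system on the torus $\Omega=\mathbb T^\nu$, with Haar measure $\mathbb P$, and the hull $v_0$ is a real Lipschitz function. In such sums only the terms supported in $\Lambda$ are kept.

The basic example is $v_0=\cos2\pi\omega$, $T\omega=\omega+\alpha$, with $W$ the XXZ coupling. After the Jordan–Wigner transformation this is the interacting Aubry–André model, that is, the Almost Mathieu operator for interacting fermions.

Many-body localization (MBL) means that such a Hamiltonian is diagonalized by a quasi-local unitary, with bounds independent of $\Lambda$. For quasi-periodic chains it was predicted in [IORH] and investigated experimentally in [S]. Its survival in the thermodynamic limit is still debated, even for random fields; see [H].

For independent random couplings, Imbrie [I] derived MBL from an assumption of limited level attraction. De Roeck, Giacomin, Huveneers and Prośniak [DGHP] proved it unconditionally on the event that the chain has no resonance, for which they obtain a probability bound exponentially small in $|\Lambda|$. Elgart and Klein [EK] treat the random XXZ chain in fixed energy intervals. For quasi-periodic fields, Mastropietro [M] proved localization in the ground state, and Sun [Su] obtained slow spreading of information by normal forms. We know of no published proof of MBL at all energies in a smooth quasi-periodic field.

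Our starting point is Chulaevsky's method of Grand Ensembles [C1, C2, C3], in which a deterministic potential depends on infinitely many independent parameters. It gives localization for one particle, and for a fixed number of particles [C4]. For the discontinuous "haarsh" hulls of [C1, C3], all resonances can be removed by excluding parameters. This is impossible for a continuous hull, since $v_0(\omega)=v_0(T\omega)$ for some $\omega$. We therefore have to treat resonances, at positive particle density, without independence along the chain.

### 1.1. Requirements for the dynamical system and the hull

We assume that $T$ is an affine map of $\mathbb T^\nu$ with unipotent linear part, for example a shift or a skew shift. We impose the condition of uniformly slow return from [C1].

**(USR)** There are $A,c_A>0$ such that $\operatorname{dist}(T^x\omega,T^y\omega)\ge c_A|x-y|^{-A}$ for all $\omega$ and $x\ne y$.

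Say that a finite interval $I$ *carries a relation* at $\omega$ if $\sum_{x\in I}c_xv_0(T^x\omega)=0$ for some nonzero $c\in\{0,\pm1\}^I$.

**(ND)** There is $J_0$ such that, at every $\omega$, at most $J_0$ pairwise disjoint intervals carry a relation.

**Lemma 1.1.** *Let $v_0=\cos2\pi\omega$ and $T\omega=\omega+\alpha$, where $\alpha$ is Diophantine and $z=e^{2\pi i\alpha}$ is transcendental. Then (USR) and (ND) hold, with $J_0=1$.*

*Proof.* (USR) is the Diophantine condition. A relation reads $\operatorname{Re}(e^{2\pi i\omega}p(z))=0$, where $p(z)=\sum c_xz^x$. Two relations give $p(z)\tilde p(1/z)=p(1/z)\tilde p(z)$. By transcendence this is an identity of nonzero Laurent polynomials. If the two intervals are disjoint, one side has only negative powers and the other only positive powers, which is impossible. ∎

The lemma covers all but countably many Diophantine $\alpha$. By the theorems of Liouville and Gelfond–Schneider, it covers every algebraic irrational.

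### 1.2. Smooth randelette expansions

Let $C_{n,k}$ be the half-open dyadic cubes of side $2^{-n}$ in $\Omega$. Choose smooth functions $0\le\varphi_{n,k}\le1$, equal to $1$ on $C_{n,k}$ and supported in the concentric cube of triple side, with derivatives of order $j$ of size $O_j(2^{jn})$. With the amplitudes of [C1], put
$$
v(\omega;\theta)=\sum_{n\ge1}a_n\sum_k\theta_{n,k}\varphi_{n,k}(\omega),\qquad a_n=2^{-2bn^2},\quad b\ge1,
$$
where the $\theta_{n,k}$ are independent and uniform on $[-1,1]$. These functions form a bounded set in $C^\infty(\Omega)$.

For each $\ell\ge1$, let $P$ run over the standard Hermitian basis on the sites $0,\dots,\ell-1$. It consists of the $4^\ell$ operators $|\sigma\rangle\langle\sigma|$, $|\sigma\rangle\langle\sigma'|+\mathrm{h.c.}$ and $i|\sigma\rangle\langle\sigma'|+\mathrm{h.c.}$ Write $|P|=\ell$, and let $P_x$ be the translates of $P$. Give each $P$ an independent family $\theta^P$, and let $(\Theta,\mathbb P^\Theta)$ be the resulting parameter space. Our Grand Ensemble is
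$$
H_\Lambda(\omega;\theta)=H^0_\Lambda(\omega)+\sum_{x,P}g^{-\beta|P|}\,v(T^x\omega;\theta^P)\,P_x. \tag{1.2}
$$
For fixed $\theta$ this is a deterministic chain. It is quasi-periodic when $T$ is a shift.

### 1.3. Main results

**Theorem 1.2.** *Assume (USR) and (ND), and fix $W$ and $\beta\ge1$. There are $g_0,c,D_0>0$ such that for each $g\ge g_0$ there is a set $\Theta^{(\infty)}(g)$, of measure at least $1-g^{-c}$, with the following property.*

*For $\theta\in\Theta^{(\infty)}(g)$ there is a function $R:\Omega\to[0,\infty]$ satisfying*
$$
\mathbb P\{R>D\}\le g^{-cD}\quad(D\ge D_0),\qquad \mathbb P\{R>0\}\to0\quad(g\to\infty,\text{ uniformly in }\theta).
$$
*For every $\omega$ and every finite interval $\Lambda$ there is a unitary $U$ such that:*

**(A)** *$UH_\Lambda U^*=g\sum_xv_0(T^x\omega)\hat n_x+\sum_IK_I$, where $K_I$ is diagonal, is supported in the interval $I$, and satisfies $\|K_I\|\le g^{1-c|I|}$.*

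**(B)** *Let $O$ act at the site $x$, with $\|O\|\le1$, and let $D\ge R(T^x\omega)$. Each of $U^*OU$ and $UOU^*$ is within $g^{-c(D+1)}$, in operator norm, of an operator supported in $[x-D,x+D]$. If $R(T^x\omega)=0$, both are within $g^{-c}$ of $O$.*

**(C)** *If $O,O'$ have norm at most $1$ and act at sites $x,y$ with $|x-y|\ge D_0$, then*
$$
\|[e^{itH_\Lambda}Oe^{-itH_\Lambda},O']\|\le(1+|t|)\,g^{-c|x-y|}\qquad(t\in\mathbb R).
$$

*If $W$ conserves the particle number, the theorem also holds with the sum in (1.2) restricted to number-conserving $P$.*

**Corollary 1.3.** *The projections $\tau_x=U^*\hat n_xU$ form a complete commuting set of integrals of motion. If $R(T^x\omega)=0$, then*
$$
\sup_t\|e^{itH_\Lambda}\hat n_xe^{-itH_\Lambda}-\hat n_x\|\le2g^{-c},
$$
*and in every eigenvector $U^*|\sigma\rangle$ the occupation of $x$ is within $g^{-c}$ of $\sigma_x$. For almost every $\omega$, there is an automorphism of the quasi-local algebra of $\mathbb Z$ which satisfies (B) and maps every $\hat n_x$ to a conserved quantity of the infinite chain.*

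The theorem does not settle the case $\theta=0$, the unperturbed model (1.1). The perturbation can be made smaller than any prescribed power of $1/g$, but the proof needs it, including its terms of long range.

From [I] we take the KAM scheme with exact rotations on resonant blocks, and the contraction of blocks to points. The expansion in diagrams, with diagonal diagrams attached to the generators, follows [DGHP]. Both papers use fractional moments, in the tradition of [AM]. High generations as a source of independence, and parameter exclusion for all phases at once, come from [C1, C2].

There are two new arguments.

1. Products of small denominators are controlled by integrating over one parameter at a time. Only the part of a denominator's smallness that is not inherited from earlier denominators is estimated probabilistically (Lemmas 4.4 and 6.1).
2. A bisection argument bounds the number of nearly degenerate intervals in a window by a constant independent of the scale and of the phase (Section 5). This replaces the assumption on level attraction.

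## 2. Scales and piecewise-constant approximants

### 2.1. Parameters

From now on $H_\Lambda$ denotes (1.2) divided by $g$. Put
$$
\gamma=g^{-1/(r+1)},\qquad\beta'=(\beta+1)(r+1),\qquad L_k=(3/2)^k,\qquad\delta_k=L_k^{-1/4}.
$$
Note that $\sum_{k\ge0}\delta_k<11$. The remaining parameters are fixed in the following order.

1. An integer $J\ge J_0$ is so large that $J\ge4\nu q$, where
$$
\Gamma=1000J,\qquad k_1=\lceil\log_{3/2}(32\beta'\Gamma)\rceil,\qquad q=\lceil\log_2(Jk_1+1)\rceil.
$$
2. $Q$ is large. We put $k_2=k_1+\lceil\log_{3/2}(288\beta'Q)\rceil$ and $k_0=qk_2$.
3. $M$ is large, and $M_k=ML_k^2$. A *$k$-window* is an interval of at most $3M_k$ sites.
4. $\mu$ is defined by $\gamma=e^{-Q\mu}$. It is large because $g$ is large.

Constants $C,C_1,C_2$ depend on the model and on $J$, but **not** on $Q,M,\mu$. Constants $C'$ may also depend on $Q$ and $M$. The symbol $o(1)$ refers to $\mu\to\infty$ and is uniform in all other variables.

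### 2.2. Approximants

A *term* $t=(x,P,n)$ is the contribution of generation $n$ to the coefficient of $P_x$ in $H_\Lambda$. Its amplitude and its *size* are
$$
\lambda_t=g^{-1-\beta|P|}a_n\ge\gamma^{\beta'|P|}a_n,\qquad s_t=\lfloor0.99\log_\gamma\lambda_t\rfloor\ge|P|.
$$
Give $W_x$ the size $r$, and the field $v_0$ the size $0$.

Let $H^{[s]}$ contain everything of size at most $s$, with each $T^x\omega$ rounded to the lower corner of its dyadic cube of side in $(\frac12\gamma^{2s+2},\gamma^{2s+2}]$. Put $E_0=H^{[0]}$, which is a sum of diagonal one-site terms. The differences $H^{[s]}-H^{[s-1]}$ give
$$
H_\Lambda=E_0+\sum_{I\subset\Lambda}\ \sum_{s\ge|I|}\Phi_{I,s},\qquad\|\Phi_{I,s}\|\le\gamma^s, \tag{2.1}
$$
with $\Phi_{I,s}$ Hermitian and supported in the interval $I$. Indeed, the change of rounding costs $C\gamma^{2s}$, and $W_x$ has norm at most $\gamma^{r+1}$. There are at most $C4^s\sqrt{Q\mu s}$ terms with given support and size $s$, each of norm at most $C\gamma^{1.01s}$.

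We call the summands of (2.1) the *data*.

Let $n(k)$ be the first generation for which, by (USR), the orbit points in any $k$-window are more than $5\cdot2^{-n(k)}$ apart. Then $a_{n(k)}\ge e^{-C'(k+1)^2}$. A term of generation $n$ is only rounded on meshes finer than $2^{-n}$. Hence, for fixed $\omega$ and inside a $k$-window, we have:

**(F1)** Conditionally on the generations $n<n(k)$, the data in disjoint intervals are independent.

**(F2)** For each term $t=(x,P,n)$ with $n\ge n(k)$, one coordinate $\xi_t$ of $\theta$ enters the data only through the summand $\xi_t\lambda_tP_x$ of $\Phi_{I,s_t}$, where $I$ is the support of $P_x$.

## 3. Recursive diagonalization

Fix $\omega,\theta,\Lambda$. The construction of this section, called the *scheme*, is defined for all data.

### 3.1. Diagrams

A *diagram* $u$ is a finite rooted tree. We identify each vertex with the diagram below it. A diagram carries:

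- an interval $I(u)$, its support;
- a matrix unit $e(u)=|\sigma\rangle\langle\sigma'|$ on an interval $K(u)\subset I(u)$, with set of *flips* $F(u)=\{x:\sigma_x\ne\sigma'_x\}$;
- an amplitude $m(u)\in\mathbb C$, an order $N(u)$, and a size $s(u)\le N(u)$.

The *leaves* are the matrix units of the $\Phi_{I,s}$. They have $K=I$ and $N=s$, and their amplitude is the matrix element. Zero amplitudes are allowed. The order of any diagram is the sum of the orders of its leaves.

After $k$ steps we have a unitary $U_k$ and a set $Z_k\subset\Lambda$ of *contracted* sites. Put $|I|_k=\#(I\setminus Z_k)$. We also have
$$
U_kH_\Lambda U_k^*=E_k+\sum_{u\in\mathcal P_k}m(u)e(u),\qquad E_k=E_0+\sum_{u\in\mathcal D_k}m(u)e(u). \tag{3.1}
$$
The *pending* diagrams $\mathcal P_k$ have size at least $L_k$. The *settled* diagrams $\mathcal D_k$ are diagonal and have size less than $L_k$. All of them satisfy $|I(u)|_k\le s(u)$. Initially $U_0=1$, $Z_0=\mathcal D_0=\emptyset$, and $\mathcal P_0$ consists of the leaves.

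For $S\subset\Lambda$, let $S^{+d}$ be the union of the intervals $I\subset\Lambda$ that meet $S$ and satisfy $|I\setminus S|_k\le d$. The index $k$ will be clear from the context.

### 3.2. Step $k$

**Resonances.** Call $u\in\mathcal P_k$ *due* if $F(u)\ne\emptyset$ and $s(u)<L_{k+1}$. A due diagram, and its support $I$, are *resonant* if
$$
|E_k(\sigma)-E_k(\sigma')|<e^{-\mu L_k}
$$
for some configurations $\sigma\ne\sigma'$ that agree outside $I$. Let $\mathsf R_k$ be the union of the resonant intervals.

**Generators.** Let $u$ be due and nonresonant, with $F=F(u)$ and $K(u)=[y_0,z_0]$. Write $\sigma^F$ for $\sigma$ flipped on $F$. The equation $[E_k,\cdot\,]=m(u)e(u)$ is solved by $m(u)d^{-1}e(u)$, where $d(\sigma)=E_k(\sigma)-E_k(\sigma^F)$.

Let $d_{y,z}$ be $d$ evaluated with the spins outside $[y,z]$ replaced by $0$. Then
$$
\frac1d=\sum_{y\le y_0}\sum_{z\ge z_0}\nabla_y\nabla_z\frac1{d_{y,z}}.
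$$
Here $\nabla_z$ is the value at $z$ minus the value at $z-1$, except that $\nabla_{z_0}$ is the value at $z_0$. The operator $\nabla_y$ is defined symmetrically.

Apply $\nabla(1/d)=-\nabla d/(dd')$ and the Leibniz rule, and expand each difference of $d$ over $\mathcal D_k$. A settled diagram $u'$ contributes only if $K(u')$ meets $F$ and contains the site where the difference is taken. It then prescribes $\sigma$ between $K(u)$ and that site.

Each resulting summand is therefore a matrix unit on $[y,z]$ with flips $F$. Its amplitude is $\pm m(u)$, times the amplitudes of at most two settled diagrams, divided by at most three *denominators* of the form $E_k(\tau)-E_k(\tau^F)$.

We call such a summand a *generator* $a\in\mathcal A_k$ of *level* $k$. Its children are $u$ and those settled diagrams. Its support is the union of their supports, and its size is the sum of their sizes, so $L_k\le s(a)<4L_k$. Its *anchor* is $\min I(u)$. Given the children and $y,z$, there are at most two generators.

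**Commutators.** Let $\mathsf A_x$ be the sum of $m(a)e(a)$ over the generators with anchor $x$. Conjugate (3.1) by $\cdots e^{\mathsf A_{x+1}}e^{\mathsf A_x}\cdots$. The nonresonant due diagrams cancel. The new terms are
$$
c\,m(u)m(a_1)\cdots m(a_j)\,[e(a_j),\dots[e(a_1),e(u)]\dots],
$$
where $u\in\mathcal P_k$, $j\ge1$, and the anchors are nondecreasing. The combinatorial coefficient $c$ is a difference of two numbers in $[0,1]$, the second coming from the conjugation of $E_k$.

Two matrix units commute unless one of them flips a site on which the other acts; in that case we say that they *interact*. Expand every commutator of interacting units into its two products, and discard those that vanish. Each remaining product is a binary *product vertex*. It has $I=I_1\cup I_2$, $F=F_1\triangle F_2$ and
$$
s=s_1+s_2-G,\qquad G=\tfrac12\min\big(s_1,\ s_2,\ s_1+s_2-|I|_k\big). \tag{3.2}
$$
We call $G\ge0$ the *gain*. Both factors have size at least $L_k$, so the new diagrams have size at least $L_{k+1}$. They are added to the pending family. Then we settle all diagonal pending diagrams of size less than $L_{k+1}$.

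**Blocks.** The *blocks* of level $k$ are the connected components $B$ of $\mathsf R_k^{+2L_k}$. Let $E^B$ be the sum of the field terms and settled terms that meet $\mathsf R_k\cap B$; they are supported in $B$. Let $V^B$ be the sum of the resonant diagrams in $B$.

For each configuration on $B\setminus\mathsf R_k$, diagonalize $E^B+V^B$, matching its eigenvalues with those of $E^B$ in increasing order. This gives a unitary $S_B$ on $B$, commuting with all other field and settled terms, such that
$$
S_B(E^B+V^B)S_B^*=E^B+\epsilon^B,\qquad\epsilon^B\text{ diagonal},\qquad\|\epsilon^B\|\le\|V^B\|.
$$
The last bound is Weyl's inequality. It lets us write each entry of $\epsilon^B$ as $\sum_uc_um(u)$ over the resonant $u$ in $B$, with $|c_u|\le1$ and $c_u$ a common real multiple of $\overline{m(u)}/|m(u)|$.

For any other pending $u$ such that $K(u)$ meets $B$, expand $S_Be(u)S_B^*$ in matrix units on $K(u)\cup B$.

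In both cases $u$ is replaced by at most $4^{|B|}$ *block vertices* with the single child $u$. They have support $I(u)\cup B$, size $s(u)$, and amplitude $m(u)$ times a coefficient of modulus at most $1$. Those coming from $\epsilon^B$ are settled.

Do this for all blocks, and put $Z_{k+1}=Z_k\cup\mathsf R_k^{+4L_k}$. This gives (3.1) for $k+1$.

All families are stable under taking adjoints, which preserves supports and sizes. Hence $E_k$ is real, $V^B$ is Hermitian and $\mathsf A_x$ is anti-Hermitian. All choices are made by a fixed translation-invariant Borel rule.

By (3.2), an iterated product has at least half the total size of its factors. Thus $N\le2^ks$ on $\mathcal P_k\cup\mathcal D_k\cup\mathcal A_k$. In particular $\mathcal A_k$ is finite, and all the series converge absolutely. Generators of the same level head disjoint subtrees, so a diagram of order $N$ contains at most $\sum_kN/L_k=3N$ generators.

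## 4. Decay bounds for admissible schemes

### 4.1. Weights and admissibility

For a generator $a$ of level $k$, let $X(a)$ be the maximum of $\ln^+(1/|d|)$ over its denominators. Thus $X(a)\le\mu L_k$. Put
$$
p(a,i)=\max_{a'}\big(X(a')-200\mu\operatorname{dist}(i,F(a'))\big)^+,
$$
where $a'$ runs over the generators strictly below $a$, and an empty maximum is $0$. Distances are ordinary lattice distances. Define
$$
p(a)=\min_{i\in F(a)}p(a,i),\qquad Y(a)=(X(a)-p(a))^+.
$$
So $Y(a)$ measures the smallness that $a$ does not inherit from earlier denominators.

Let $\kappa_0=1$ and $\kappa_{k+1}=\kappa_k+4\delta_k\le45$, and put $\varepsilon_k=\exp(-\mu L_k^{3/4})$. The *$k$-boxes* are the dyadic intervals of $\mathbb Z$ with length in $[L_k,2L_k)$.

We define weights $w$ recursively. Let $w^-(u)$ be the product of the weights of the children of $u$, and $w^-=1$ for leaves. Leaves and product vertices have $w=w^-$. Block vertices have $w=4^{-|B|}w^-$. For a $k$-box $\Delta$, put
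$$
\Xi_k(\Delta)=\sum_{a\in\mathcal A_k\text{ anchored in }\Delta}e^{-\mu\kappa_kN(a)}\,w^-(a)\,e^{Y(a)/2}.
$$
The *fee* $f_k(\Delta)$ is the least integer $f\ge0$ with $\Xi_k(\Delta)\le e^{\mu f}/\varepsilon_k$. For $a$ anchored in $\Delta$, put $f(a)=f_k(\Delta)$ and
$$
w(a)=w^-(a)\,e^{Y(a)/2-\mu f(a)}.
$$

Call two sites $x<y$ *$j$-separated* if $|[x,y]|_j>20L_j$. The scheme is **$k$-admissible** if the following two conditions hold for all $j<k$.

**(S$_j$)** No interval of at most $M_j$ sites contains more than $J$ pairwise $j$-separated points of $\mathsf R_j$.

**(T$_j$)** For every interval $I$, $\ \sum_{\Delta\cap I\ne\emptyset}f_j(\Delta)\le Q^2\big(L_j+|I|L_j^{-1/2}\big)$.

In the rest of this section the scheme is $k$-admissible.

### 4.2. Geometry

**Lemma 4.1.**

*(a) A step $j<k$ contracts at most $\frac\Gamma4L_j(1+|I|/M_j)$ new sites of an interval $I\subset\Lambda$. At most $\Gamma(1+|I|/M_j)$ of its blocks meet $I$.*

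*(b) For $j\le k$ we have $|I|\le2|I|_j+\Gamma L_j$. Hence blocks of level $j<k$ and generators of level $j\le k$ have length at most $2\Gamma L_j$, and all the diagrams built so far satisfy $|I(u)|\le2\Gamma s(u)$.*

*(c) There is $C_1$ with the following property. If the volumes and data of two $k$-admissible schemes agree within distance $C_1L_j$ of a site, then their generators, weights and fees of level $j\le k$ agree at that site. So do their blocks and rotations of level $j<k$.*

*Proof.* (a) Take a maximal family of $j$-separated points of $\mathsf R_j$. The sets $\{x\}^{+24L_j}$ around them cover $\mathsf R_j^{+4L_j}$, and each has at most $49L_j$ uncontracted sites. At most $J(1+|I|/M_j)+4$ of them meet $I$. This gives the first bound. Every block in the interior of $I$ contains at least $L_j$ newly contracted sites, which gives the second.

(b) Sum (a), using $\sum_{i<j}L_i\le2L_j$ and the fact that $M$ is large.

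(c) By (b), the objects of step $j$ at a site are determined by $Z_j$ and by the diagrams of size less than $L_{j+1}$ within distance $CL_j$. These are determined by their leaves and by the objects of earlier steps on their supports. So the radii of dependence satisfy $r_j\le r_{j-1}+CL_j$. ∎

### 4.3. Counting diagrams

For a family $\mathcal U$ of diagrams put
$$
\|\mathcal U\|_\kappa=\sup_x\sum_{u\in\mathcal U,\ x\in I(u)}e^{-\mu\kappa N(u)}w(u).
$$
For $0<\delta\le1$, the number of nondecreasing sequences of $n$ points in an interval of $\ell$ sites is at most
$$
\binom{\ell+n}{n}\le e^{\delta\ell}(2/\delta)^n. \tag{4.1}
$$

**Lemma 4.2.** *For $j\le k$ we have $\|\mathcal P_j\cup\mathcal D_j\|_{\kappa_j}\le1-2^{-j-1}$, $\|\mathcal A_j\|_{\kappa_j}\le\varepsilon_j^{-2}$ and $f_j\le L_j$. Moreover, for every $j$-box $\Delta$,*
$$
\sum_{a\text{ anchored in }\Delta}e^{-\mu\kappa_jN(a)}w^-(a)\le CL_j^5, \tag{4.2}
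$$
*even if generators of level $j$ are formed from all due diagrams, resonant or not.*

*Proof.* At most $s^24^s$ leaves of size $s$ contain a given site, so the first bound holds for $j=0$. Assume it for $j$.

Each of the at most three children of $a$ meets a fixed interval of length $CL_j$, and there are at most $CL_j^2$ choices of $y,z$. This proves (4.2). Since $Y\le\mu L_j$, we get $f_j\le\lceil L_j/2\rceil\le L_j$. The definition of the fee gives $\|\mathcal A_j\|_{\kappa_j}\le C/\varepsilon_j\le\varepsilon_j^{-2}$.

Now let $j<k$. A new product of order $N\ge L_j$ whose support contains $x$ lies in a fixed interval of $4\Gamma N$ sites. Suppose it has $n$ generators. By (4.1), the position of the initial pending diagram, the anchors, and the sides of the multiplications can be chosen in at most
$$
4\Gamma Ne^{4\Gamma\delta_jN}(4/\delta_j)^n\le e^{\mu\delta_jN}(4/\delta_j)^n
$$
ways. Each factor has order at least $L_j$, and $\sum_{N\ge L_j}e^{-3\mu\delta_jN}\le2\varepsilon_j^3/\delta_j$. So the $\kappa_{j+1}$-norm of the new products is at most
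$$
\frac{2\varepsilon_j^3}{\delta_j}\sum_{n\ge1}\Big(\frac{8\varepsilon_j}{\delta_j^2}\Big)^n\le\varepsilon_j.
$$
Also $\|\mathcal P_j\|_{\kappa_{j+1}}\le\varepsilon_j$.

In the block stage, the factor $4^{-|B|}$ compensates for the number of block vertices. The enlargement of supports multiplies the norm by at most $2\Gamma L_j$. Since $4\Gamma L_j\varepsilon_j\le2^{-j-2}$, the induction closes. ∎

### 4.4. The total cost of blocks and fees

In the next two lemmas, $u$ belongs to $\mathcal P_j\cup\mathcal D_j$ with $j\le k$, or to $\mathcal A_j$ with $j<k$. We write $N=N(u)$, and sums run over the vertices of $u$.

**Lemma 4.3.** *We have*
$$
\sum_{\text{block vertices}}L_{\rm level}\le CN,\qquad\sum_{\text{generators}}f(a)\le CN\ln Q.
$$

*Proof.* The gains telescope: $\sum G=N-s(u)\le N$. Call $s-|I|_j$ the *slack* of a vertex at step $j$. By (3.2), a product formed at step $j$ has gain at least $\frac12\min(L_j,\text{slack of either factor})$. A generator has at least the slack of each of its children.

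*Blocks.* Suppose that a support meets a block of level $j$. Either it is entirely contracted at step $j$, or it crosses a layer of $\mathsf R_j^{+4L_j}\setminus\mathsf R_j^{+2L_j}$ and loses at least $L_j$ uncontracted sites. In both cases the slack is afterwards at least $L_j$.

Consider a maximal string of consecutive block vertices, with common size $s$ and last level $j_*$. By Lemma 4.1, it has at most $\Gamma(1+2\Gamma s/M_j)$ vertices of level $j$.

For fixed $j$, the strings containing such vertices head disjoint subtrees. The terms with $s/M_j$ therefore contribute at most $CN\sum_jL_j/M_j\le CN$ in total.

The remaining contribution of a string is at most $3\Gamma L_{j_*}$. The first product vertex above the string has gain at least $L_{j_*}/2$, and it serves at most four strings. At most three strings have no product above them, and they have $L_{j_*}\le N$. This proves the first bound.

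*Fees.* Let $e_j(x)\in[0,1]$ be the maximum of $f_j(\Delta)/L_j$ over the boxes within distance $2\Gamma L_j$ of $x$. By (T$_i$), on an interval $I$ with $|I|\ge L_j$ the average of $\sum_{i\le j}e_i$ is at most
$$
\sum_{i\le j}\min\Big(1,\ CQ^2\big(L_i/L_j+L_i^{-1/2}\big)\Big)\le C\ln Q.
$$
Put
$$
\varrho_j=\mathbf 1_{\Lambda\setminus Z_j}\exp\Big(-K_0^{-1}\sum_{i\le j}e_i\Big),\qquad K_0=C\ln Q,
$$
and $\varrho_j(I)=\sum_{x\in I}\varrho_j(x)$. If $|I|_j\ge L_j$, then $|I|\le2\Gamma|I|_j$. For a suitable constant in $K_0$, Jensen's inequality then gives $\varrho_j(I)\ge|I|_j/2$.

Define modified sizes $\tilde s$ and gains $\tilde G$ by the rules of Section 3, with $\varrho_j(I)$ in place of $|I|_j$. The functions $\varrho_j$ decrease with $j$ and vanish on earlier blocks. So the modified slacks and gains are nonnegative, and $\sum\tilde G\le N$.

Formula (3.2) can be written as
$$
s=\max\big(s_1+\tfrac12s_2,\ s_2+\tfrac12s_1,\ \tfrac12(s_1+s_2+|I|_j)\big). \tag{4.3}
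$$
The last entry matters only when $|I|_j\ge L_j$. By induction, $\tilde s\ge s/2$.

On the support of a generator $a$ of level $j$ we have $e_j\ge f(a)/L_j$. Hence $\varrho_j(I(a))\le e^{-f(a)/(K_0L_j)}\tilde s(a)$. The modified slack of $a$ is thus at least $f(a)/4K_0$, and its parent has $\tilde G\ge f(a)/8K_0$. Each product vertex has just one generator as a child, and a generator at the root has $f\le N$. This proves the second bound. ∎

### 4.5. Inherited small denominators

**Lemma 4.4.** *$\sum X(a)\le12\sum Y(a)+C\mu N$.*

*Proof.* Define a third size $\hat s$, with gains $\hat G$, by using the true length $|I|$ in (3.2) and adding $|B|$ at each block vertex. By (4.3), $\hat s\ge\max(s,|I|)$. By Lemma 4.3, $\sum\hat G\le CN$.

Give each product vertex the *value* $20\mu\hat G$, and each block vertex of level $j$ the value $\mu L_j$. The values sum to at most $C\mu N$.

Fix $t>0$. Call a generator *big* if $X(a)>t$. Call a big generator *inherited* if $p(a)>t$ and $X(a)<2p(a)$, and *new* otherwise. The set of $t$ for which $a$ is new has measure at most $2Y(a)$.

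The big generators form a forest under ancestry, and the leaves of this forest are new. It has no more branching vertices than leaves. So it splits into at most $2\#\{\text{new}\}$ ascending chains, in which every member but the first is inherited and has exactly one child in the forest.

**Claim.** *If $a_0,\dots,a_3$ are consecutive in such a chain, the path from $a_0$ up to $a_3$ contains a vertex of value greater than $t$.*

Let $L=L_{{\rm level}(a_0)}$, so that $t<\mu L$. If the claim fails, the path has no block vertex, and all its gains $\hat G$ are less than $L/20$.

All generators below $a_1$ have $X\le\mu L$. Hence $X(a_1)<2\mu L$ and $X(a_2)<4\mu L$. For $j\ge1$, the inequality $p(a_j)>t$ puts every flip of $a_j$ within $L/50$ of a flip of a big generator below it. Consequently
$$
F(a_1),\ F(a_2),\ F(a_3)\ \text{ lie within distance }L/10\text{ of }I(a_0). \tag{4.4}
$$

At each product on the path both factors have $\hat s\ge L$. Since the gain is small, both supports have more than $0.9L$ sites, and they overlap in fewer than $0.1L$ sites. So the factor off the path extends the support by more than $0.8L$, either to the left or to the right.

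Among the factors multiplied directly with $a_0,a_1,a_2$, two are attached on the same side. Say they are attached to $a_i$ and $a_j$, with $i<j$, on the right. The overlap of $a_j$ with its co-factor is then at distance more than $0.7L$ from $I(a_0)$. By (4.4), $a_j$ has no flip there. The two factors interact, so the co-factor flips a site $y$ of the overlap, and so does the product.

The support now extends more than $0.7L$ on both sides of $y$. A later co-factor containing $y$ would overlap it in more than $0.1L$ sites, which is excluded. A generator has the same flips as its off-diagonal child. So the flip at $y$ persists, and $y\in F(a_{j+1})$. This contradicts (4.4) and proves the claim.

A chain with $n$ members contains $\lfloor(n-1)/3\rfloor$ such paths, and all these paths have disjoint interiors. Therefore
$$
\#\{\text{big}\}\le6\,\#\{\text{new}\}+3\,\#\{\text{vertices of value}>t\}.
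$$
Integrating over $t$ proves the lemma. ∎

By Lemma 4.2, $w(u)\le e^{C\mu N}$. By Lemma 4.3,
$$
w(u)\ge\exp\big(\tfrac12\textstyle\sum Y-C\mu N\ln Q\big).
$$
Together with Lemmas 4.2 and 4.4, these bounds give, in each of the families considered,
$$
\sum X(a)\le C\mu N\ln Q,\qquad\#\{u:\ x\in I(u),\ N(u)=N\}\le e^{C\mu N\ln Q}. \tag{4.5}
$$
Now $|m(u)|\le\gamma^Ne^{3\sum X}$ and $\gamma=e^{-Q\mu}$. For large $Q$ we obtain
$$
\sum_{u:\ x\in I(u),\ N(u)=N}|m(u)|\le\gamma^{0.9N}. \tag{4.6}
$$

### 4.6. Quasi-locality

**Lemma 4.5.** *Let $O$ be supported in an interval $I_0$, with $\|O\|\le1$. Suppose that $|I|\le2|I|_k+R_0$ for all intervals $I_0\subset I\subset\Lambda$. Then $U_k^*OU_k=\sum_{N\ge0}O_N$, where $O_N$ is supported in $I_0^{+N}$ and*
$$
\|O_N\|\le e^{11R_0+22|I_0|}\gamma^{3N/4}\qquad(N\ge1).
$$
*If $I_0\cap Z_k=\emptyset$, then $O_0=O$. The same holds for $U_kOU_k^*$.*

*Proof.* Expand all exponentials in nested commutators, and apply the block rotations exactly. The rotations preserve norms and enlarge supports only by contracted sites.

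Let $O_N$ collect the terms whose generators have total order $N$. Their supports and anchors lie in $I_0^{+N}$, which has $\ell\le2|I_0|+4N+R_0$ sites. At each level the anchors are monotone. By (4.1) and (4.6),
$$
\|O_N\|\le\gamma^{0.8N}\prod_{j<k}\Big[e^{\delta_j\ell}\sum_{n\ge0}\Big(\frac4{\delta_j}\sum_{N'\ge L_j}\gamma^{0.1N'}\Big)^n\Big]\le2\gamma^{0.8N}e^{11\ell}.\qquad∎
$$

By Lemma 4.1(b), one may always take $R_0=\Gamma L_k$. If there are no blocks of levels in $[j,k)$, one may take $R_0=\Gamma L_j$.

When we replace a projection by a local approximation, we use its normalized partial trace. This at most doubles the error, and gives a Hermitian operator of norm at most $1$.

## 5. Separation of finite-volume spectra

Let $\operatorname{gap}H_I$ be the least distance between two eigenvalues of $H_I$, counted with multiplicity. Call an interval $I$ **$k$-singular** if
$$
|I|\le2\Gamma L_k\quad\text{and}\quad\operatorname{gap}H_I<e^{-\mu L_k/2}.
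$$
Our aim is the following property of $\theta$.

**(Sp$_k$)** For every $\omega$, a $k$-window contains at most $J$ disjoint $k$-singular intervals.

### 5.1. Resonant intervals are singular

**Lemma 5.1.** *In a $k$-admissible scheme, if $I$ is resonant at step $k$, then $\hat I=I^{+4L_k}$ is $k$-singular. Consequently (Sp$_k$) implies (S$_k$).*

*Proof.* We have $|\hat I|_k\le10L_k$, so $|\hat I|\le2\Gamma L_k$.

Let $\sigma,\sigma'$ be the resonant pair, and let $O=|\sigma\rangle\langle\sigma'|$, restricted to $I^{+L_k}$. This interval contains every settled term that meets $I$. Therefore $[E_k,O]=(E_k(\sigma)-E_k(\sigma'))O$. By (4.6),
$$
\|[H_\Lambda,U_k^*OU_k]\|\le2e^{-\mu L_k}.
$$

Put $O'=\sum_{N\le L_k}O_N$, which is supported in $I^{+2L_k}$. We have $\|[H_\Lambda,O_N]\|\le C|\operatorname{supp}O_N|\,\|O_N\|$. The terms of $H_\Lambda$ that meet $I^{+2L_k}$ and leave $\hat I$ have range greater than $L_k$. Hence
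$$
\|[H_{\hat I},O']\|\le3e^{-\mu L_k}.
$$

If $\hat I$ were not singular, $O'$ would be within $3\cdot2^{|\hat I|}e^{-\mu L_k/2}=o(1)$ of its diagonal part in an eigenbasis of $H_{\hat I}$. That part is a normal operator. But $\|O'\|=1+o(1)$ and $\|O'^2\|=o(1)$, since $O^2=0$. This is a contradiction.

Finally, $k$-separated points of $\mathsf R_k$ give disjoint intervals $\hat I$. ∎

### 5.2. Initial scale bounds

**Lemma 5.2.** *For $k<k_0$ and large $g$, (Sp$_k$) holds for every $\theta$. The set of $\omega$ for which $[-M_k,M_k]$ contains a $k$-singular interval has measure $o(1)$.*

*Proof.* Only finitely many intervals are involved. For each of them, $H_I$ tends uniformly to $\sum v_0(T^x\omega)\hat n_x$ as $g\to\infty$. So a singular interval carries a relation up to an error $o(1)$.

The first assertion follows from (ND) and the compactness of $\Omega$. For the second, note that a given relation holds only on a null set of phases. Otherwise Poincaré recurrence would contradict (ND). ∎

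### 5.3. A Minami-type estimate for distinguishable states

**Lemma 5.3.** *Let $H,P$ be Hermitian $n\times n$ matrices, with $\|P\|\le1$, and let $0<\rho\le1$. Consider the set of $t\in\mathbb R$ for which there are a number $E$ and unit vectors $\psi_1,\psi_2$ with*
$$
\|(H+tP-E)\psi_i\|\le\delta,\qquad|\langle\psi_1,P\psi_1\rangle-\langle\psi_2,P\psi_2\rangle|\ge\rho.
$$
*This set has measure at most $Cn^5\delta/\rho^3$.*

*Proof.* Put $\delta'=20\delta/\rho$ and $\rho'=\rho/4n$. The $\psi_i$ are within $\rho/20$ of the spectral subspace of $[E-\delta',E+\delta']$. So the compression of $P$ to this subspace is at distance at least $\rho/4$ from each scalar in $[-1,1]$. In an eigenbasis, there are thus $a<b$ with $E_b-E_a\le2\delta'$ and
$$
|P_{ab}|\ge\rho'\quad\text{or}\quad|P_{aa}-P_{bb}|\ge\rho'.
$$

Outside a discrete set of $t$, the ordered eigenvalues and suitable eigenvectors are analytic, and $E_a'=P_{aa}$. Identically equal branches satisfy neither alternative. The sum $\Sigma_j=E_1+\dots+E_j$ is concave, with $|\Sigma_j'|\le n$ and
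$$
\Sigma_j''=-2\sum_{a\le j<b,\ E_a\ne E_b}\frac{|P_{ab}|^2}{E_b-E_a}.
$$
Hence $\int|P_{ab}|^2(E_b-E_a)^{-1}dt\le n$. For fixed $a,b$, the first alternative therefore has measure at most $2n\delta'/\rho'^2$.

Moreover, $(E_b-E_a)'$ has total variation at most $8n$. Divide $\mathbb R$ into $Cn/\rho'$ intervals on which it oscillates by at most $\rho'/2$. On each of them the second alternative has measure at most $C\delta'/\rho'$. Summing over $a,b$ finishes the proof. ∎

Call $I$ **$\ell$-bad** if there are a number $E$, unit vectors $\psi_1,\psi_2$, and a Hermitian operator $O$ with $\|O\|\le1$, supported in a subinterval of length at most $\ell$, such that
$$
\|(H_I-E)\psi_i\|\le\gamma^{4\beta'\ell},\qquad|\langle\psi_1,O\psi_1\rangle-\langle\psi_2,O\psi_2\rangle|\ge\tfrac12.
$$
For $k\ge k_0$, put $j_i=k-k_0+ik_2$ for $0\le i\le q$. Let $\mathcal L_k$ consist of the $2q$ numbers $2\Gamma L_{j_i}$ and $36L_{j_i+k_1}$, with $0\le i<q$.

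**Lemma 5.4.** *Let $k\ge k_0$. Outside a set of $\theta$ of measure at most $\gamma^{L_{k-k_0}}$, the following hold for all $\ell\in\mathcal L_k$.*

*(a) For every $\omega$, a $k$-window contains fewer than $2\nu$ disjoint $\ell$-bad intervals of length at most $2\Gamma L_k$.*

*(b) The set of $\omega$ for which $[-M_k,M_k]$ contains such an interval has measure at most $\gamma^\ell$.*

*Proof.* Note that $L_k\le C'\ell$. Fix $\omega$ and $I$, and allow the residual $2\gamma^{4\beta'\ell}$ in the definition of badness.

If $I$ is bad, some basis operator $P_x$ with $|P|\le\ell$ has expectations differing by at least $4^{-\ell}/2$. Apply Lemma 5.3 in the variable $\xi_t$, where $t=(x,P,n(k))$. Conditionally on the generations below $n(k)$, the probability of badness is at most $e^{C'\ell}\gamma^{3\beta'\ell}$. Fubini's theorem and Markov's inequality give (b).

By covariance it suffices to prove (a) for one window. There $H_I$ is $e^{C'\ell}$-Lipschitz in $\omega$. So it is enough to consider a net of $e^{C'\ell}\gamma^{-4\nu\beta'\ell}$ phases, with the doubled residual. By (F1), the probability that (a) fails is at most $e^{C'\ell}\gamma^{(6-4)\nu\beta'\ell}$. ∎

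### 5.4. An arbitrary scale

**Lemma 5.5.** *Let $k\ge k_0$, and suppose that the schemes in all intervals are $k$-admissible. Let $j=j_i$ with $i<q$, and let $I=I_-\cup\{z\}\cup I_+$, with $|I|\le2\Gamma L_k$. Assume that neither $I_-$ nor $I_+$ contains a $j'$-singular interval with $j\le j'<j+k_1$. Assume also that $I$ is not $\ell$-bad for any $\ell\in\mathcal L_k$. Then*
$$
\operatorname{gap}H_I\ge e^{-\mu L_{j+k_2}/2}.
$$

*Proof.* Put $L=L_{j+k_1}$, $\ell_1=2\Gamma L_j$ and $\ell_2=36L$. Run $j+k_1$ steps of the scheme separately in $I_-$ and $I_+$, and let $U$ be the product of the two unitaries. By Lemma 5.1 there are no blocks of level $\ge j$. So Lemma 4.5 applies with $R_0=\Gamma L_j$.

It shows that $\tau_x=U^*\hat n_xU$ is within $o(1)$ of an operator of range $\ell_1$. It also shows that $\tau_x$ is within $\gamma^{0.6L}$ of an operator supported in $[x-5L,x+5L]$. By (4.6) and (2.1),
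$$
\|[H_I,\tau_x]\|\le\gamma^{L/2}\qquad\text{for }|x-z|>6L.
$$

Let $\psi$ be a normalized eigenvector of $H_I$, and let $|x-z|>6L$. Suppose that both $\tau_x\psi$ and $(1-\tau_x)\psi$ had norm at least $\gamma^{L/4}$. After normalization they would have residual at most $\gamma^{L/4}\le\gamma^{4\beta'\ell_1}$, by the choice of $k_1$. Since $\tau_x$ distinguishes them, $I$ would be $\ell_1$-bad.

Hence $U\psi=\phi\otimes|\sigma\rangle+o(1)$, where $\phi$ is a unit vector on the core $\{|x-z|\le6L\}$ and $\sigma$ is a configuration outside it.

Take two orthonormal eigenvectors, with corresponding pairs $(\phi,\sigma)$ and $(\phi',\sigma')$. If $\sigma\ne\sigma'$, some $\tau_x$ distinguishes them. If $\sigma=\sigma'$, then $\langle\phi,\phi'\rangle=o(1)$, and $U^*|\phi\rangle\langle\phi|U$ distinguishes them. This last operator is within $o(1)$ of an operator of range $\ell_2$. To see this, expand $|\phi\rangle\langle\phi|$ in at most $4^{13L}$ matrix units and apply Lemma 4.5 on each side of $z$, keeping the terms $N\le L$.

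Since $I$ is not $\ell_2$-bad, the two eigenvalues differ by more than $\gamma^{4\beta'\ell_2}$. By the choice of $k_2$, this is at least $e^{-\mu L_{j+k_2}/2}$. ∎

**Lemma 5.6.** *Let $k\ge k_0$. Suppose that all schemes are $k$-admissible and that (Sp$_j$) holds for $j<k$. Then every $k$-singular interval contains an $\ell$-bad interval for some $\ell\in\mathcal L_k$. Consequently, Lemma 5.4(a) implies (Sp$_k$).*

*Proof.* Let $|I|\le2\Gamma L_k$, and suppose that $I$ contains no such bad interval. Since $M$ is large, $I$ is a $j_0$-window.

A family of intervals with at most $J$ pairwise disjoint members can be pierced by $J$ points. So there is a set $S$ of at most $Jk_1<2^q$ points that meets every $j$-singular subinterval of $I$ with $j_0\le j<j_0+k_1$.

We show by induction on $i\le q$ that a subinterval containing fewer than $2^i$ points of $S$ is not $j$-singular for $j_i\le j<j_i+k_1$. For $i=0$ this is the choice of $S$.

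Given a subinterval with fewer than $2^{i+1}$ points of $S$, choose a site $z$ in it that leaves fewer than $2^i$ points on each side. By the induction hypothesis Lemma 5.5 applies. It shows that the subinterval is not $j$-singular for any $j\ge j_{i+1}$.

Since $j_q=k$, the interval $I$ is not $k$-singular. Finally, Lemma 5.4(a) bounds the number of disjoint $k$-singular intervals in a window by $2\nu\cdot2q\le J$. ∎

## 6. Products of small denominators

It remains to establish (T$_k$). For a $k$-box $\Delta$, let $\Delta^+$ be its $C_1L_k$-neighborhood. Let $h$ take the value $L_k^{1/2}$ or one of the values $L_j\in(L_k^{1/2},L_k)$.

For $\Lambda\subset\Delta^+$, let $\mathcal G(\Lambda,h)$ be the event that the scheme in $\Lambda$ is $k$-admissible and has no block of a level $j<k$ with $L_j>h$. Let $\mathbb E_k$ denote expectation in $\theta$, conditional on the generations below $n(k)$.

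**Lemma 6.1.** *For every $\omega$, $\ \mathbb E_k\big[\mathbf 1_{\mathcal G(\Lambda,h)}\,\Xi_k(\Delta)\big]\le e^{CQ\mu h}$.*

*Proof.* Put $\ell=3\Gamma h$ and $s_*=2\beta'\ell$. If $L_k<4s_*$, the claim follows from (4.2) and $Y\le\mu L_k$. Assume from now on that $L_k\ge4s_*$.

We may enlarge $\Xi_k$ by including the generators formed from all due diagrams. We use
$$
e^{Y(a)/2}\le1+\sum_{d}\ \sum_{i\in F(a)}\big(e^{-p(a,i)}/|d|\big)^{1/2}, \tag{6.1}
$$
where $d$ runs over the denominators of $a$. The contribution of the term $1$ is bounded by (4.2).

*Step 1: choice of a variable.* For every $P$ with $|P|\le\ell$, choose a generation $n\ge n(k)$ for which the terms $t=(x,P,n)$ have size $s_t\in[s_*,2s_*]$. This is possible: the size at $n(k)$ is less than $s_*$, and until it exceeds $s_*$ it grows by $o(s_*)+1$ per generation. For these terms $\lambda_t\ge\gamma^{1.1s_t}$.

Let $L_{k_*}\le s_*<L_{k_*+1}$ and $U=U_{k_*}$. Then $U$ does not depend on any of the chosen variables $\xi_t$. On $\mathcal G$, Lemma 4.5 shows that $U^*\hat n_iU$ is within $o(1)$ of an operator supported in an interval of length at most $\ell$ containing $i$.

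Let $d=E_k(\tau)-E_k(\tau^F)$ and $i\in F$. Expanding that operator in the basis, we find a chosen term $t=(x,P,n)$, whose support contains $i$, such that
$$
\big|\langle\tau|UP_xU^*|\tau\rangle-\langle\tau^F|UP_xU^*|\tau^F\rangle\big|\ge4^{-\ell}/2. \tag{6.2}
$$
There are at most $e^{Ch}$ pairs $(i,t)$. Fix one, and keep in (6.1) only the denominators that satisfy (6.2). Fix all the coordinates of $\theta$ except $\xi=\xi_t$, and let $I_t$ be the support of $P_x$.

Split the set of $\xi$ for which $\mathcal G$ holds according to the values of the fees $f_j$, $j<k$. These are independent of $\xi$ when $L_{j+1}\le s_t$. For the other $j$, Lemma 4.1(c) shows that only $C$ boxes are affected. So there are at most $\prod_{j<k}(1+L_j)^C\le e^{Ch}$ classes. Let $S$ be one of them.

*Step 2: dependence on $\xi$.* All blocks are formed at steps with $L_{j+1}\le s_t$, and these steps do not involve $\xi$. Therefore all $\xi\in S$ have the same diagrams, the same rotations and the same coefficients. Only leaf amplitudes and denominators vary.

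We claim that for $\xi,\xi'\in S$, every denominator $d$ of level at most $k$, with flip set $F$, satisfies
$$
|d(\xi)-d(\xi')|\le|\xi-\xi'|\,e^{-200\mu\operatorname{dist}(I_t,F)}. \tag{6.3}
$$
Assume this for the levels below $j$. A diagram in $\mathcal P_j\cup\mathcal D_j$ of order $N$ has at most $9N$ denominators. By (4.5) at both points, its amplitude changes by at most
$$
10N|\xi-\xi'|\,\gamma^Ne^{C\mu N\ln Q}.
$$
For large $Q$, the sum of these changes over the diagrams of order $N$ containing a given site is at most $\gamma^{0.9N}|\xi-\xi'|$.

By Lemma 4.1, a diagram that meets $F$ can depend on $\xi$ only if $N\ge\max(s_t,\operatorname{dist}(I_t,F)/C)$. We sum over $N$ and use $|\Lambda|\le Cs_t^2$. This gives (6.3) at level $j$, provided $Q$ is large.

We also need a lower bound. Let $L_{k'}\le s_t<L_{k'+1}$. The $\xi$-dependent part of $U_{k'}H_\Lambda U_{k'}^*$ is exactly $\xi\lambda_tU_{k'}P_xU_{k'}^*$. By (4.6),
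$$
\|U_{k'}-U\|\le C|\Lambda|\gamma^{0.9L_{k_*}}=o(4^{-\ell}).
$$
The operator $E_k$ differs from the diagonal part of $U_{k'}H_\Lambda U_{k'}^*$ by two kinds of diagrams:

- members of $\mathcal P_{k'}$ of size at least $L_k\ge2s_t$;
- products involving a generator of level at least $k'$.

Both kinds have order at least $4s_t/3$. Their total change is therefore at most
$$
C|\Lambda|\gamma^{1.2s_t}|\xi-\xi'|=o(4^{-\ell})\,\lambda_t|\xi-\xi'|.
$$
Thus the denominators satisfying (6.2) obey
$$
|d(\xi)-d(\xi')|\ge\rho\,|\xi-\xi'|,\qquad\rho=e^{-CQ\mu h}. \tag{6.4}
$$

*Step 3: integration.* Fix an integer $p\in[0,\mu L_k]$, and consider the pairs $(a,\xi)$ with $p\le p(a,i)<p+1$. Cut $[-1,1]$ into intervals $\mathcal I$ of length at most $\epsilon=e^{-p-300\mu\ell}$. In each interval that meets $S$, choose a point $\xi_*\in S$.

Let $\xi\in S\cap\mathcal I$, and let $a'$ be a generator below $a$. We have $\operatorname{dist}(i,F(a'))\le\operatorname{dist}(I_t,F(a'))+\ell$. By (6.3) and the definition of $p(a,i)$, each denominator of $a'$ changes between $\xi$ and $\xi_*$ by at most $e^{1-100\mu\ell}e^{-X(a')}$, where $X(a')$ is evaluated at $\xi$.

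Hence all the numbers $X(a')$, $p(a')$ and $Y(a')$ change by at most $Ce^{-100\mu\ell}$. There are at most $C3^k$ generators below $a$, and the fees are constant on $S$. It follows that
$$
w^-(a;\xi)\le2w^-(a;\xi_*).
$$

By (6.4), $\int_{S\cap\mathcal I}|d|^{-1/2}d\xi\le C(\epsilon/\rho)^{1/2}$. Now apply (4.2) at $\xi_*$, and sum over the at most $3/\epsilon$ intervals. The contribution of $p$ to the integral over $S$ is at most
$$
CL_k^5\,e^{-p/2}(\epsilon\rho)^{-1/2}=CL_k^5\,e^{150\mu\ell}\rho^{-1/2}\le e^{CQ\mu h}.
$$
Summing over $p$, $S$ and $(i,t)$ finishes the proof. ∎

Choose $C_2$ so that the variables
$$
\zeta_k(\Delta)=\sum_h\sum_{\Lambda\subset\Delta^+}e^{-C_2Q\mu h}\,\mathbf 1_{\mathcal G(\Lambda,h)}\,\Xi_k(\Delta)
$$
satisfy $\mathbb E_k\zeta_k(\Delta)\le1/M_k$. Here $\Xi_k$ is computed in the volume $\Lambda$.

**Lemma 6.2.** *Outside a set of $\theta$ of measure at most $\gamma^{L_k}$, for every $\omega$ and every interval $I$ of at most $M_k$ sites,*
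$$
\sum_{\Delta\cap I\ne\emptyset}\ln^+\zeta_k(\Delta)\le CQ\mu L_k. \tag{6.5}
$$
*If (6.5) holds, all schemes are $k$-admissible, and (Sp$_j$) holds for $j<k$, then (T$_k$) holds for all schemes.*

*Proof.* Divide the boxes meeting $I$ into $C$ classes, so that within each class the sets $\Delta^+$ are disjoint. By (F1), in each class
$$
\mathbb E_k\prod_\Delta\big(1+\zeta_k(\Delta)\big)\le e.
$$
So, for fixed $\omega$ and $I$, the sum over a class exceeds $t$ with probability at most $e^{1-t}$.

By covariance, only $CL_k$ positions of $I$ need to be considered. The variables $\zeta_k$ involve only data of size less than $L_{k+1}$. They therefore depend on $\omega$ only through the rounded orbit in a $k$-window.

Since $T$ is affine and unipotent, this rounded orbit is constant on the faces of an arrangement of at most $e^{CQ\mu L_k}$ hyperplanes in $[0,1)^\nu$. The number of faces has a bound of the same form. Taking $t=CQ\mu L_k$, with $C$ large, proves (6.5).

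For the second assertion, fix any volume $\Lambda$. By Lemma 4.1(c), $f_k(\Delta)$ can be computed in $\Lambda\cap\Delta^+$. Let $h(\Delta)$ be the maximum of $L_k^{1/2}$ and of those $L_j$, $j<k$, for which $\Delta^+$ contains a $j$-singular interval. By Lemma 5.1 the event $\mathcal G(\Lambda\cap\Delta^+,h(\Delta))$ holds. Hence
$$
f_k(\Delta)\le1+C_2Q\,h(\Delta)+\mu^{-1}\ln^+\zeta_k(\Delta).
$$

Let $I$ be any interval. By (Sp$_j$), the value $h(\Delta)=L_j>L_k^{1/2}$ occurs for at most $C(1+|I|/M_j)$ boxes meeting $I$. Therefore
$$
\sum_{\Delta\cap I\ne\emptyset}h(\Delta)\le C\big(L_k+|I|L_k^{-1/2}\big).
$$
Together with (6.5), this gives (T$_k$) with $CQ$ in place of $Q^2$. Since $C$ does not depend on $Q$, the assertion follows. ∎

## 7. Good parameter sets. Proof of the main results

Let $\Theta^{(\infty)}(g)$ be the set on which the conclusions of Lemma 5.4, for $k\ge k_0$, and the bound (6.5), for $k\ge0$, all hold. Its complement has measure at most $C\gamma\le g^{-c}$. Fix $\theta\in\Theta^{(\infty)}(g)$.

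We show by induction that, for all $\omega$ and $\Lambda$, the scheme is $k$-admissible and (Sp$_j$) holds for $j<k$. For $k=0$ there is nothing to prove. Given this for $k$, Lemma 5.2 or Lemma 5.6 gives (Sp$_k$). Lemma 5.1 then gives (S$_k$), and Lemma 6.2 gives (T$_k$).

### 7.1. Proof of (A)

Fix $\omega$ and $\Lambda$. By (4.6), the pending part of (3.1) tends to $0$ and $E_k$ converges. Let $U$ be a limit point of the unitaries $U_k$.

Let $K_I$ be $g$ times the sum of the settled diagrams with support $I$. For single sites, include also the rounding error of the field, which is at most $Cg\gamma^2$. These diagrams have order at least $|I|/2\Gamma$, so (4.6) gives (A).

### 7.2. Proof of (B)

Let $k(\omega)$ be the supremum of those $k$ for which $[-M_k,M_k]$ contains a $k$-singular interval. Put $R(\omega)=2\Gamma L_{k(\omega)+1}$, and $R(\omega)=0$ if there is no such $k$. Lemmas 5.2, 5.4(b) and 5.6 give the stated bounds on the distribution of $R$.

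Let $R=R(T^x\omega)<\infty$ and $j>k(T^x\omega)$. By Lemma 5.1, every site contracted at step $j$ lies in a $j$-singular interval. An interval containing both $x$ and such a site thus has length at least $M_j/2$. Summing Lemma 4.1(a), we get
$$
|I|\le2|I|_k+R/2
$$
for all $k$ and all intervals $I\ni x$. If $R=0$, the site $x$ is never contracted.

Apply Lemma 4.5 with $R_0=R/2$, and let $D\ge R$. The terms $O_N$ not supported in $[x-D,x+D]$ have $N\ge\max(1,D/4)$. Their total norm is at most
$$
2e^{6R+22}\gamma^{\frac34\max(1,D/4)}\le g^{-c(D+1)}.
$$
If $R=0$, then also $O_0=O$. These bounds are uniform in $k$ and pass to the limit $U$.

### 7.3. Proof of (C)

Choose $k$ with $L_k\le|x-y|/20\Gamma<L_{k+1}$. Apply Lemma 4.5 with $R_0=\Gamma L_k$. The operators $U_kOU_k^*$ and $U_kO'U_k^*$ are within $\gamma^{L_k/2}$ of operators supported within distance $2\Gamma L_k$ of $x$ and $y$, respectively.

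The terms of $E_k$ commute and have length at most $2\Gamma L_k$. So the evolution generated by $E_k$ keeps the first support within $4\Gamma L_k$ of $x$, where it is disjoint from the second.

By Duhamel's formula and (4.6), the pending terms change the evolved operator by at most $Cg|t|L_k\gamma^{0.9L_k}$. Here the factor $g$ restores the normalization of (1.2). This proves (C) for $D_0$ large.

### 7.4. Number-conserving ensembles

Suppose that all the data conserve the particle number. Match eigenvalues within each number sector when defining $S_B$. Then all the $U_k$ conserve the particle number.

Require the operator $O$ in the definition of $\ell$-bad to be number-conserving, and in Lemma 5.5 take eigenvectors of definite particle number. The operators used in Lemmas 5.5 and 6.1, and their partial traces, are then number-conserving. They expand in the number-conserving basis operators, and the proof is otherwise unchanged. This completes the proof of Theorem 1.2. ∎

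### 7.5. Proof of Corollary 1.3

The finite-volume assertions follow from (A), (B) and the conservation of $\tau_x$.

For almost every $\omega$, all the numbers $R(T^x\omega)$ are finite. By (B), for each one-site operator $O$, the families $U^*OU$ and $UOU^*$, indexed by $\Lambda$, are precompact in norm. Along a diagonal subsequence $\Lambda\uparrow\mathbb Z$, the two conjugations therefore converge strongly to mutually inverse automorphisms satisfying (B).

The interaction (1.2) decays exponentially, so the finite-volume dynamics converge strongly to the dynamics of the infinite chain [BR, §6.2.1]. Hence the limits of the $\tau_x$ are conserved. ∎
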